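\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RNP}{{\rm RNP}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lin}{\operatorname{span}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{\|#1\|_{\rm th}}

\begin{document}

\title{Doubling metric spaces admit bilipschitz embeddings into Banach spaces of type $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\noindent{\bf Abstract.} We prove that every doubling metric space
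admits a bilipschitz embedding into a Banach space of type $2$ and
cotype $2+\varepsilon$, and into a Banach space of type
$2-\varepsilon$ and cotype $2$. The distortion depends only on the
doubling constant, and $\varepsilon=0$ is impossible. This applies
to the Heisenberg group, which embeds neither into a space with
the Radon-Nikod\'ym property nor into $L_1$. We deduce the result
from a stronger one: every nonsuperreflexive Banach space has a
quotient into which all finite doubling spaces embed, with
distortion depending only on the doubling constant. It follows
that all doubling spaces have metric cotype $2$, which answers a
question of Naor, and that a Banach space is nonsuperreflexive if
and only if the discrete Heisenberg group embeds into one of its
quotients.

\section{Introduction}

A basic problem of the theory of metric embeddings is to determine
which Banach spaces are needed to accommodate metric spaces that
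are finite-dimensional in the following sense. (We refer to
\cite{BL00,Ost13,Pis16} for background on Banach spaces and metric
embeddings. All Banach spaces are real and all balls are closed.)

\begin{definition}\label{D:Doubling}
Let $\lambda\ge2$ be an integer. A metric space is {\it
$\lambda$-doubling} if each of its balls can be covered by
$\lambda$ balls of half the radius. It is {\it doubling} if it is
$\lambda$-doubling for some $\lambda$.
\end{definition}

Assouad \cite{Ass83} proved that if $(M,d)$ is doubling and
$0<\gamma<1$, then $(M,d^\gamma)$ admits a bilipschitz embedding
into a Euclidean space. For the metric $d$ itself this fails, as
Semmes \cite{Sem96} deduced from the differentiability theorem of
Pansu \cite{Pan89}. It fails even for subsets of a Hilbert space
\cite{Ope26}. Differentiation excludes many infinite-dimensional
targets as well, in particular all spaces with the Radon-Nikod\'ym
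property (\RNP).

\begin{theorem}[\cite{CK06,LN06,CK10}]\label{T:Known}
The Heisenberg group with its subriemannian metric is a doubling
space which admits no bilipschitz embedding into a Banach space
with the \RNP, and no bilipschitz embedding into $L_1$.
\end{theorem}

The statement on the \RNP\ holds for large classes of metric
spaces, see \cite{CK09} and the recent paper \cite{CES26}.
Ostrovskii \cite{Ost14a} proved it for all spaces containing a
thick family of geodesics. The Laakso space \cite{LP01} is a
doubling example. In \cite{Ost14b} he showed that the Heisenberg
group contains no bilipschitz image of a thick family. So there
are at least two different reasons for which a doubling space can
fail to embed.
\medskip

How far do these obstructions reach? For the Laakso space the
answer is known. Johnson and Schechtman \cite{JS09}, following
Bourgain's work on trees \cite{Bou86}, embedded the Laakso graphs
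with uniformly bounded distortions into every nonsuperreflexive
space. Among such spaces are the nonreflexive spaces of type $2$
of James \cite{Jam78} and Pisier-Xu \cite{PX87}. Since $L_1$ is
nonsuperreflexive, there is no such theorem for the Heisenberg
group. This leaves the possibility that the Heisenberg group, or
some more complicated doubling space, embeds into no space of
nontrivial type, or even into no space of finite cotype. Our main
result says that, apart from the Hilbertian case, type and cotype
never prevent an embedding.

\begin{theorem}\label{T:main}
Let $1<p\le2\le q<\infty$ and $(p,q)\ne(2,2)$. There is a Banach
space of type $p$ and cotype $q$ into which every doubling metric
space admits a bilipschitz embedding, with distortion bounded in
terms of the doubling constant only.
\end{theorem}

The pair $(2,2)$ has to be excluded by Theorem \ref{T:Known},
because a space of type $2$ and cotype $2$ is isomorphic to a
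Hilbert space \cite{Kwa72}. To the best of our knowledge it was
not known whether the Heisenberg group embeds into any space of
nontrivial type. Cheng and Liu \cite{CL26} recently embedded all
snowflaked metric spaces into spaces of finite cotype. As in
Assouad's theorem, the passage from $d$ to $d^\gamma$ is essential
there.
\medskip

We obtain Theorem \ref{T:main} by showing that the
Johnson-Schechtman embedding theorem holds for all doubling spaces
if one may pass to a quotient of the target. A metric space is
{\it locally finite} if all of its balls are finite.

\begin{theorem}\label{T:Quot}
There are constants $D(\lambda)<\infty$ such that every
nonsuperreflexive Banach space $X$ has a quotient $Y$ with the
following properties, for all $\lambda$.
\begin{itemize}

\item[{\bf (a)}] Every finite $\lambda$-doubling metric space
embeds into $Y$ with distortion at most $D(\lambda)$.

\item[{\bf (b)}] Every locally finite doubling metric space admits
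a bilipschitz embedding into $Y$.

\item[{\bf (c)}] If $\mathcal U$ is a free ultrafilter on
$\mathbb N$, then every $\lambda$-doubling metric space embeds
into the ultrapower $Y^{\mathcal U}$ with distortion at most
$D(\lambda^2)$.

\end{itemize}
\end{theorem}

\begin{corollary}\label{C:Heis}
A Banach space $X$ is nonsuperreflexive if and only if the
discrete Heisenberg group, with a word metric, admits a
bilipschitz embedding into a quotient of $X$.
\end{corollary}

The ``if'' part is known, see \cite{ANT13}. Quotients cannot be
dispensed with, as the case $X=L_1$ shows \cite{CK10}.
\medskip

In his survey of the Ribe program Naor \cite{Nao12} asked whether
every doubling space has Markov type $2$, and whether every
doubling space has metric cotype $2$. In both questions he singled
out the Heisenberg group. The first question was answered by Ding,
Lee, and Peres \cite{DLP13}. Theorem \ref{T:main} answers the
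second.

\begin{corollary}\label{C:Cotype}
Every $\lambda$-doubling metric space $(M,d)$ has metric cotype
$2$. Moreover, for every $n$ there is an even $m\le C\sqrt n$ such
that all $f:\Z_m^n\to M$ satisfy
\[
\sum_{j=1}^n\mathbb E_x\left[d\left(f\left(x+\tfrac
m2e_j\right),f(x)\right)^2\right]\le\Gamma^2m^2\,\mathbb
E_{x,\varepsilon}\left[d(f(x+\varepsilon),f(x))^2\right].
\]
Here $x\in\Z_m^n$ and $\varepsilon\in\{-1,0,1\}^n$ are independent
and uniformly distributed, $C$ is an absolute constant, and
$\Gamma$ depends only on $\lambda$.
\end{corollary}

The main part of our argument does not involve Banach spaces. For
a real function $f$ on a metric space and a pair of points
$e=(x,y)$ we write
\[
\nabla f(e)=\frac{f(x)-f(y)}{d(x,y)}\quad(x\ne y),\qquad \nabla
f(x,x)=0.
\]

\begin{definition}\label{D:Threshold}
Let $I$ and $E$ be finite sets. A {\it threshold matrix} on
$I\times E$ is a matrix of the form
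\[
A(i,e)=c(e)\,\one[t(e)\le s(i)],
\]
where $c:E\to[-1,1]$, $t:E\to\Z$, and $s:I\to\Z$. For an arbitrary
real matrix $A$ on $I\times E$ we denote by $\tn A$ the infimum of
$\sum_k|\beta_k|$ over all representations of $A$ as a finite sum
$\sum_k\beta_kA_k$ with threshold matrices $A_k$.
\end{definition}

\begin{theorem}\label{T:Threshold}
For every $\lambda$ there is $C(\lambda)<\infty$ such that on
every finite $\lambda$-doubling metric space $(M,d)$ there is a
finite family $\{\varphi_i\}_{i\in I}$ of real functions
satisfying
\begin{itemize}

\item $\max_{i\in I}|\varphi_i(x)-\varphi_i(y)|\ge d(x,y)$ for all
$x,y\in M$.

\item The matrix $A(i,e)=\nabla\varphi_i(e)$ on $I\times M^2$ has
$\tn A<C(\lambda)$.

\end{itemize}
\end{theorem}

We prove Theorem \ref{T:Threshold} in Section \ref{S:Threshold}.
In Section \ref{S:Emb} we factor averages of threshold matrices
through an arbitrary nonsuperreflexive space $X$. For this we use
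the equal-signs-additive sequences of Brunel and Sucheston
\cite{BS75,BS76}, with one block for each term of the average.
This way of using them in embedding problems is due to Ostrovskii
and Randrianantoanina \cite{OR17}. The factorization assigns a
vector of $X$ to each {\it pair} of points. These vectors need not
be the difference quotients of a map into $X$, but they become the
difference quotients of a map into a quotient of $X$.

\begin{remark}
The proof gives $D(\lambda)\le\exp\exp(\lambda^{O(1)})$. We have
no reason to think that this is close to optimal.
\end{remark}

\section{Proof of Theorem \ref{T:Threshold}}\label{S:Threshold}

In this section $(M,d)$ is a finite $\lambda$-doubling space with
at least two points. We denote by $\Lip(f)$ and $\|f\|_\infty$ the
Lipschitz constant and the supremum norm of $f$ on its domain. We
use the doubling condition in the following form.
\begin{itemize}
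\item[{\bf (P)}] A subset of a ball of radius $2^jt$ whose points
are at mutual distances greater than $t$ has at most
$\lambda^{j+1}$ elements.
\end{itemize}

\noindent{\bf Outline of the argument.} We start, as in
\cite{Ass83}, with tent functions at all scales and locations. On
a small ball the tents of larger scales may span a space of large
dimension. We perturb them so that this dimension is bounded in
terms of $\lambda$, while the Lipschitz constants stay bounded
(Proposition \ref{P:Rank}). The splines of \cite{AH13,HT14} have
such a local finite-dimensionality property, but the constructions
in those papers give H\"older exponents below $1$, which is not
enough for our purpose. We then show that bounded local dimension
implies a bound on $\tn{\cdot}$ (Proposition \ref{P:Matrix}).
\medskip

\noindent{\bf Cubes.} We use a standard variant of the dyadic
cubes of \cite{Chr90}.

\begin{definition}\label{D:Forest}
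Let $0<\tau\le\frac1{100}$. A {\it $\tau$-forest} is a finite
family of subsets $Q\subset M$, called {\it cubes}, each with a
center $z_Q$ and a radius $r_Q>0$, such that
\begin{itemize}

\item $B(z_Q,11r_Q)\subset Q\subset B(z_Q,12r_Q)$.

\item If two different cubes $R$ and $Q$ intersect and $r_R\le
r_Q$, then $R\subset Q$ and $r_R\le\tau r_Q$. In this case we
write $R<Q$.

\end{itemize}
Cubes with different radii are regarded as different even if they
coincide as sets.
\end{definition}

Maximal cubes are called {\it roots}, and the maximal cubes among
those $R$ with $R<Q$ are the {\it children} of $Q$. Incomparable
cubes are disjoint. The cubes containing a given point form a
chain, and the sum of those of their radii which do not exceed $t$
is at most $t/(1-\tau)\le\frac43t$. The {\it core} and the {\it
tent} of $Q$ are
\[
Q^\circ=B(z_Q,2r_Q),\qquad \psi_Q(x)=\max\{r_Q-d(x,z_Q),0\}.
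\]

\begin{lemma}\label{L:Forests}
For each $0<\tau\le\frac1{100}$ there are $\tau$-forests $\mathcal
T_1,\dots,\mathcal T_K$, where $K$ depends only on $\lambda$ and
$\tau$, such that for any two different points $x,y\in M$ one of
the forests contains a cube $Q$ with
\begin{equation}\label{E:Sep}
2r_Q\le d(x,y)<4r_Q\quad\hbox{and}\quad d(x,z_Q)\le r_Q/4.
\end{equation}
\end{lemma}

\begin{proof}
Consider the finitely many numbers $r=2^k$, $k\in\Z$, for which
some distance in $M$ belongs to $[2r,4r)$. For each of them let
$Z_r$ be a maximal subset of $M$ with mutual distances greater
than $r/4$. By {\bf (P)} we can color $Z_r$ greedily with
$\lambda^8$ colors so that points of the same color are at
distances greater than $32r$. Let $T$ be the least integer with
$2^{-T}\le\tau$. We construct one forest for each color and each
residue of $k$ modulo $T$. It has a cube with center $z$ and
radius $r=2^k$ whenever $k$ has the given residue and $z\in Z_r$
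has the given color. Then \eqref{E:Sep} follows from the
maximality of $Z_r$.

The cubes of one forest are defined in order of increasing radius.
The cube $Q$ with center $z$ and radius $r$ is the union of
$B(z,11r)$ and all cubes of smaller radius which meet this ball.
By induction these cubes have diameters at most $24\tau r$, so
$Q\subset B(z,12r)$. Hence cubes of the same radius are disjoint.

Let $R$ be a cube of smaller radius which meets $Q$. If $R$ meets
$B(z,11r)$, then $R\subset Q$. Otherwise $R$ meets a cube $R'$ of
radius less than $r$ which meets $B(z,11r)$. By induction one of
$R,R'$ contains the other. As $R'\subset R$ is impossible, we get
$R\subset R'\subset Q$.
\end{proof}

\noindent{\bf Perturbed tents of bounded local dimension.} The
following proposition is the main step of the proof.

\begin{proposition}\label{P:Rank}
For every $\lambda$ there are $\tau\in(0,\frac1{100}]$,
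$m\in\mathbb N$, and $\Lambda<\infty$ such that for every
$\tau$-forest in a finite $\lambda$-doubling space $M$ there are
functions $\varphi_Q:M\to\R$, indexed by the cubes, with the
following properties.
\begin{itemize}

\item[{\bf (a)}] $\Lip(\varphi_Q)\le\Lambda$,
$\|\varphi_Q-\psi_Q\|_\infty\le r_Q/4$, and $\varphi_Q$ vanishes
outside $Q^\circ$.

\item[{\bf (b)}] $\dim\lin\{\varphi_P|_Q:~P\ge Q\}\le m$ for every
cube $Q$.

\end{itemize}
\end{proposition}

Fix a $\tau$-forest. A {\it nested system} $V$ assigns to each
cube $Q$ a linear space $V_Q$ of functions on $Q$, containing the
constants, in such a way that $v|_R\in V_R$ whenever $v\in V_Q$
and $R<Q$. A function $g$ on $Q$ is called {\it $L$-far from
$V_Q$} if
\[
\|g-\xi\|_\infty>r_Q\quad\hbox{for all }\xi\in V_Q\hbox{ with
}\Lip(\xi)\le L.
\]

In the next lemma we follow one function down the forest. In each
cube either the function, suitably normalized, is far from $V_Q$,
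or we correct it so that it agrees with an element of $V_Q$ on the
core. The number of corrections affecting a given pair of points
is not bounded. The point of the proof is that any increase of the
difference quotient at this pair is paid for by a decrease of a
positive quantity attached to the same pair, see \eqref{E:Pay}.

\begin{lemma}\label{L:One}
Let $V$ be a nested system, let $L\ge1$, and suppose that
\begin{equation}\label{E:tau}
\tau\le\frac1{100(L+3)^2}.
\end{equation}
Let $f$ be a $1$-Lipschitz function on a cube $S$. Then there are
a function $f^*$ on $S$ and a family of cubes, called {\rm
active}, each labelled {\rm near} or {\rm far}, such that
\begin{itemize}

\item[{\bf (a)}] The active cubes are $S$, all children of far
cubes, and those children of near cubes $Q$ which are not
contained in $Q^\circ$.

\item[{\bf (b)}] $\Lip(f^*)\le6L+8$, and
$|f^*(x)-f(x)|\le2\min\{r_S,\dist(x,M\setminus S)\}$ for $x\in S$.

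\item[{\bf (c)}] If $Q$ is near and $R\subset Q^\circ$ is a child
of $Q$, then $f^*|_R\in V_R$.

\item[{\bf (d)}] If $Q$ is far, then there are a $2$-Lipschitz
function $g$ on $Q$ which is $L$-far from $V_Q$ and a function
$g^*\in V_Q+\R f^*|_Q$, such that $\Lip(g^*)\le6L+8$ and
$\|g-g^*\|_\infty\le r_Q/2$.

\end{itemize}
\end{lemma}

\begin{proof}
For pairs $e=(x,y)$ and $\tilde e=(\tilde x,\tilde y)$ let
$d(e,\tilde e)=\max\{d(x,\tilde x),d(y,\tilde y)\}$. Going down
from $S$, we attach to each active cube $Q$ a function $f_Q$ on
$Q$ and, for each $e\in Q^2$, a number $a_Q(e)>0$ and a function
$v_Q^e\in V_Q$. The values of $a_Q(e)$ and $v_Q^e$ at
$e=(z_Q,z_Q)$ are denoted by $\alpha_Q$ and $w_Q$. We require that
for all $e,\tilde e\in Q^2$
\begin{gather}
|\nabla(f_Q-v_Q^e)(e)|\le a_Q(e),\label{E:I1}\\
|a_Q(e)-a_Q(\tilde e)|+\Lip(v_Q^e-v_Q^{\tilde
e})\le\alpha_Q\,\frac{d(e,\tilde e)}{24r_Q}.\label{E:I2}
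\end{gather}
We start with $f_S=f$, $a_S(e)=1$, and $v_S^e=0$.
\medskip

\noindent{\bf (1)} {\it The step at an active cube $Q$.} In parts
{\bf (1)} and {\bf (2)} we omit the subscript $Q$. Taking $\tilde
e=(z,z)$ in \eqref{E:I2} we get
\begin{equation}\label{E:Osc}
|a(e)-\alpha|+\Lip(v^e-w)\le\alpha/2\qquad(e\in Q^2).
\end{equation}
By \eqref{E:I1} and \eqref{E:Osc} the function
$g=(f_Q-w)/\alpha$ is $2$-Lipschitz. We are going to define a
correction $h$, the corrected function $f'=f_Q-h$, and new data
$a'(e)$ and $v'^e\in V_Q$.

If $g$ is $L$-far from $V_Q$, we label $Q$ far and let $h=0$,
$a'(e)=a(e)$, $v'^e=v^e$.

Otherwise we label $Q$ near and pick $\xi\in V_Q$ with
$\Lip(\xi)\le L$ and $\|g-\xi\|_\infty\le r$. Let
\[
\bar v=w+\alpha\xi\in V_Q,\qquad u=g-\xi=\frac{f_Q-\bar
v}{\alpha},\qquad \rho(x)=\frac14\max\{d(x,z)-2r,0\}.
\]
Then $|u|\le r$, $\Lip(u)\le L+2$, and $\Lip(\rho)\le\frac14$. Put
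\[
\theta(s)=\begin{cases}0&\hbox{ if }s\le-r,\\
(s+r)^2/(4r)&\hbox{ if }|s|\le r,\\
s&\hbox{ if }s\ge r,\end{cases}\qquad
H(s,t)=\theta(s-t)-\theta(-s-t).
\]
We have $\theta(s)-\theta(-s)=s$. The derivative $\theta'$ is
nonnegative, nondecreasing, and $\frac1{2r}$-Lipschitz, and
$\theta'(s)+\theta'(-s)=1$. Since
\[
\partial_1H=\theta'(s-t)+\theta'(-s-t),\qquad
\partial_2H=-\theta'(s-t)+\theta'(-s-t),
\]
on the half-plane $t\ge0$ we have
\begin{equation}\label{E:H}
|\partial_2H|\le\partial_1H\le1,\qquad
|\partial_1H(s,t)-\partial_1H(\tilde s,\tilde t)|\le\frac{|s-\tilde
s|+|t-\tilde t|}r.
\end{equation}
Also $H(s,0)=s$, $|H(s,t)|\le|s|$ for $t\ge0$, and $H(s,t)=0$ if
$|s|\le r$ and $t\ge2r$. We let $h(x)=\alpha H(u(x),\rho(x))$.
Then
\begin{equation}\label{E:h}
|h|\le\alpha r,\qquad h=0\hbox{ outside }B(z,10r),\qquad f'=\bar
v\hbox{ on }Q^\circ.
\end{equation}

For $e=(x,y)\in Q^2$ let $\eta(e)\in[0,1]$ be the average of
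$\partial_1H$ over the (possibly degenerate) segment joining
$(u(y),\rho(y))$ and $(u(x),\rho(x))$. Integrating along this
segment and using \eqref{E:H} we get $|\nabla
h(e)-\alpha\eta(e)\nabla u(e)|\le\alpha\eta(e)/4$, that is,
\begin{equation}\label{E:Grad}
\left|\nabla f'(e)-(1-\eta(e))\nabla f_Q(e)-\eta(e)\nabla\bar
v(e)\right|\le\eta(e)\,\frac\alpha4.
\end{equation}
We define
\[
a'(e)=(1-\eta(e))\,a(e)+\eta(e)\,\frac\alpha4,\qquad
v'^e=(1-\eta(e))\,v^e+\eta(e)\,\bar v.
\]

\noindent{\bf (2)} {\it Passing to the children.} We claim that in
both cases, for all $e,\tilde e\in Q^2$,
\begin{gather}
|\nabla(f'-v'^e)(e)|\le a'(e),\qquad \alpha/4\le a'(e)\le
a(e),\label{E:New1}\\
\Lip(v'^e-v^e)\le(4L+2)\,(a(e)-a'(e)),\label{E:Pay}\\
|a'(e)-a'(\tilde e)|+\Lip(v'^e-v'^{\tilde
e})\le(L+3)^2\alpha\,\frac{d(e,\tilde e)}r.\label{E:New2}
\end{gather}
For a far cube this is clear from \eqref{E:I1}--\eqref{E:Osc}. Let
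$Q$ be near. Then \eqref{E:New1} follows from \eqref{E:I1},
\eqref{E:Grad}, and $a(e)\ge\alpha/2$. By \eqref{E:Osc},
\[
a(e)-a'(e)\ge\eta(e)\,\frac\alpha4,\qquad
\Lip(v'^e-v^e)=\eta(e)\Lip(\bar
v-v^e)\le\eta(e)\,\alpha\left(L+\tfrac12\right),
\]
which gives \eqref{E:Pay}.

To prove \eqref{E:New2}, endow $\R\times V_Q$ with the seminorm
$|a|+\Lip(v)$. Write $\omega(e)=(a(e),v^e)$,
$\omega'(e)=(a'(e),v'^e)$, and $\bar\omega=(\alpha/4,\bar v)$.
Then
\[
\omega'(e)-\omega'(\tilde e)=(1-\eta(e))(\omega(e)-\omega(\tilde
e))+(\eta(e)-\eta(\tilde e))(\bar\omega-\omega(\tilde e)).
\]
By \eqref{E:H} we have $|\eta(e)-\eta(\tilde e)|\le(L+3)d(e,\tilde
e)/r$. By \eqref{E:Osc} the seminorm of $\bar\omega-\omega(\tilde
e)$ is at most $\frac34\alpha+L\alpha+\frac12\alpha\le(L+2)\alpha$.
Together with \eqref{E:I2} this gives \eqref{E:New2}.

The active children $R$ of $Q$ are prescribed by {\bf (a)}. For
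them we let $f_R=f'|_R$, $a_R(e)=a'(e)$, and $v_R^e=v'^e|_R$.
Condition \eqref{E:I1} for $R$ is contained in \eqref{E:New1}.
Since $\alpha\le4\alpha_R$ and $r_R\le\tau r$, condition
\eqref{E:I2} for $R$ follows from \eqref{E:New2} and
\eqref{E:tau}. This completes the recursion.
\medskip

\noindent{\bf (3)} {\it The function $f^*$.} We extend each $h_Q$
by zero outside $Q$, let $h_Q=0$ for inactive cubes, and set
$f^*=f-\sum_Qh_Q$. On an active cube $Q$ we have
\begin{equation}\label{E:fstar}
f^*=f_Q-\sum_{R\le Q}h_R.
\end{equation}
In the situation of {\bf (c)} neither $R$ nor any cube below it is
active. So $f^*=f'_Q$ on $R$, and {\bf (c)} follows from
\eqref{E:h}.

If $R\le Q$ are active, then $\alpha_R\le
a_Q(z_R,z_R)\le\frac32\alpha_Q$ by \eqref{E:New1} and
\eqref{E:Osc}. Hence \eqref{E:h} gives, for every active $Q$,
\begin{equation}\label{E:Tail}
\sum_{R\le Q,~r_R\le t}|h_R(x)|\le2\alpha_Qt\qquad(x\in Q,~t>0).
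\end{equation}
Since $B(z_R,11r_R)\subset R$, it also gives
\begin{equation}\label{E:Pad}
h_R(x)\ne0\hbox{ and }y\notin R\quad\Longrightarrow\quad r_R\le
d(x,y).
\end{equation}
These two statements, with $Q=S$, imply the second inequality in
{\bf (b)}.

We show next that for every active cube $Q$
\begin{equation}\label{E:LipStar}
\Lip(f^*|_Q-w_Q)\le(6L+8)\alpha_Q.
\end{equation}
Let $e=(x,y)\in Q^2$, $x\ne y$, and let $P\le Q$ be the smallest
active cube containing both $x$ and $y$. All cubes between $P$ and
$Q$ are active. Adding the inequalities \eqref{E:Pay} for these
cubes, including $P$ and $Q$, we get
\[
\Lip\left(v'^e_P-v_Q^e|_P\right)\le(4L+2)\,(a_Q(e)-a'_P(e)).
\]
Together with \eqref{E:New1} for $P$ this yields
\[
|\nabla(f'_P-v_Q^e)(e)|\le(4L+2)\,a_Q(e)\le(6L+3)\alpha_Q.
\]
At the points $x$ and $y$ the function $f'_P-f^*$ equals the sum
of the $h_R$ over the active cubes $R<P$, and none of these
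contains both points. By \eqref{E:Pad} and \eqref{E:Tail} we get
$|\nabla(f'_P-f^*)(e)|\le4\alpha_Q$. Finally,
$\Lip(v_Q^e-w_Q)\le\alpha_Q/2$. These three estimates prove
\eqref{E:LipStar}.

For $Q=S$, \eqref{E:LipStar} is the first inequality in {\bf (b)}.
If $Q$ is far, we take the function $g$ of part {\bf (1)} and
$g^*=(f^*|_Q-w_Q)/\alpha_Q$. Since $h_Q=0$, \eqref{E:fstar} and
\eqref{E:Tail} give $\|g-g^*\|_\infty\le2\tau r_Q$. With
\eqref{E:LipStar} this proves {\bf (d)}.
\end{proof}

In the core of a near cube the corrected function no longer needs
a dimension of its own. We use this dimension for the tent of the
cube.

\begin{lemma}\label{L:Round}
Let $V$ be a nested system, and let $L\ge1$ satisfy \eqref{E:tau}.
Then there is a nested system $W$ with $V_Q\subset W_Q$ and $\dim
W_Q\le\dim V_Q+1$, such that each cube $Q$ satisfies at least one
of the following conditions.
\begin{itemize}

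\item[{\bf (A)}] There is a function $\varphi:M\to\R$, vanishing
outside $Q^\circ$, such that $\Lip(\varphi)\le6L+8$,
$\|\varphi-\psi_Q\|_\infty\le r_Q/4$, and $\varphi|_R\in W_R$ for
all $R<Q$.

\item[{\bf (B)}] There are a $2$-Lipschitz function $g$ on $Q$
which is $L$-far from $V_Q$ and a function $g^*\in W_Q$, such that
$\Lip(g^*)\le6L+8$ and $\|g-g^*\|_\infty\le r_Q/2$.

\end{itemize}
\end{lemma}

\begin{proof}
We apply Lemma \ref{L:One} repeatedly, always with the same $V$
and $L$. First we apply it to the zero function on each root.
Whenever a cube $Q$ is near in one of the applications and
$S\subset Q^\circ$ is a child of $Q$, we apply it to $\psi_Q|_S$.
By Lemma \ref{L:One}{\bf (a)}, each cube $Q$ is active in exactly
one application. Let $F_Q$ be the restriction to $Q$ of the
function $f^*$ produced by that application, and let $W_Q=V_Q+\R
F_Q$.

If a child $R$ of $Q$ is active in the same application as $Q$,
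then $F_Q|_R=F_R$. Otherwise $F_Q|_R\in V_R$ by Lemma
\ref{L:One}{\bf (c)}. So $W$ is a nested system. Far cubes satisfy
{\bf (B)} by Lemma \ref{L:One}{\bf (d)}.

Let $Q$ be near. We let $\varphi=F_S$ on each child $S\subset
Q^\circ$ of $Q$, and $\varphi=\psi_Q$ at all other points of $M$.
Then $\varphi$ vanishes outside $Q^\circ$. By Lemma
\ref{L:One}{\bf (b)} we have $\|\varphi-\psi_Q\|_\infty\le2\tau
r_Q$, and $|\nabla\varphi(x,y)|\le6L+8$ if $x$ and $y$ lie in the
same child $S\subset Q^\circ$. For all other pairs the same lemma
gives $|\varphi-\psi_Q|\le2d(x,y)$ at both $x$ and $y$, so
$|\nabla\varphi(x,y)|\le5$.

A child of $Q$ which is not contained in $Q^\circ$ has diameter
less than $r_Q$. It therefore misses $B(z_Q,r_Q)$, and $\varphi$
vanishes on it. Thus $\varphi|_R\in W_R$ for all children $R$ of
$Q$, and hence for all $R<Q$. This is {\bf (A)}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Rank}]
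We choose the constants in the following order:
\[
n=192^{\lambda^9}+1,\qquad L_0=1,\quad L_j=6L_{j-1}+8,\qquad
\tau=\frac1{100(L_n+3)^2}.
\]
Let $V^0$ be the nested system of constant functions. For
$j=1,\dots,n$ let $V^j$ be obtained by applying Lemma
\ref{L:Round} to $V^{j-1}$ and $L_{j-1}$. We claim that each cube
$Q$ satisfies {\bf (A)} in at least one of these $n$ steps.

Suppose not, and let $g_j,g_j^*$ be the functions given by {\bf
(B)} in step $j$. Write $r=r_Q$. Subtracting the same constant
from $g_j$ and $g_j^*$, we may assume that $g_j(z_Q)=0$. If $i<j$,
then $g_i^*\in V_Q^{j-1}$ and $\Lip(g_i^*)\le L_i\le L_{j-1}$.
Hence $\|g_j-g_i^*\|_\infty>r$, and so
\begin{equation}\label{E:Apart}
\|g_j-g_i\|_\infty>r/2.
\end{equation}
Let $Z$ be a maximal subset of $Q$ with mutual distances greater
than $r/16$. By {\bf (P)}, $|Z|\le\lambda^9$. The functions $g_j$
take values in $[-24r,24r]$, which we divide into $192$ intervals
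of length $r/4$. By the choice of $n$ there are $i<j$ such that at
each point of $Z$ the values of $g_i$ and $g_j$ lie in the same
interval. As $g_j-g_i$ is $4$-Lipschitz, we get
$\|g_j-g_i\|_\infty\le r/4+4r/16=r/2$. This contradicts
\eqref{E:Apart} and proves the claim.

Let $\varphi_Q$ be the function given by {\bf (A)} in one of the
steps. Then {\bf (a)} holds with $\Lambda=L_n$. For $P>Q$ we have
$\varphi_P|_Q\in V_Q^n$, and $\dim V^n_Q\le n+1$. So {\bf (b)}
holds with $m=n+2$.
\end{proof}

\noindent{\bf From bounded local dimension to threshold matrices.}
A threshold matrix remains one if we add zero rows, or replace
some rows by zero rows: it suffices to take $s(i)<\min t$ in these
rows. So these operations do not increase $\tn{\cdot}$. A family
of sets is {\it laminar} if any two of its members are either
disjoint or comparable by inclusion.

\begin{lemma}\label{L:Elem}
\begin{itemize}

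\item[{\bf (a)}] If $\{E_i\}_{i\in I}$ is a laminar family of
subsets of $E$ and $|c|\le1$, then the matrix
$A(i,e)=c(e)\one[e\in E_i]$ has $\tn A\le2$.

\item[{\bf (b)}] If $\sum_i|A(i,e)|\le1$ for each $e$, then $\tn
A\le2$.

\item[{\bf (c)}] Multiplying the rows of $A$ by numbers from
$[-1,1]$ increases $\tn A$ by a factor of at most $2$.

\end{itemize}
\end{lemma}

\begin{proof}
{\bf (a)} The set $E$ can be ordered so that all $E_i$ are
intervals: list the maximal proper subsets in the family one after
another, and order each of them by induction. Then $A$ is a
difference of two threshold matrices.

{\bf (b)} Such a matrix is a convex combination of matrices having
one entry $\pm1$ in each column and zeros elsewhere. These are
covered by {\bf (a)}, with disjoint sets $E_i$.

{\bf (c)} The vector of multipliers is a difference of two convex
combinations of $\{0,1\}$-valued vectors.
\end{proof}

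\begin{lemma}\label{L:Cross}
Let $U$ be a normed space with $\dim U\le m$, and let
$\kappa_j=4\cdot12^{m-j}$. For any $b_1,\dots,b_m\in U$ with
$\|b_j\|\le\kappa_j$ there are $b'_1,\dots,b'_m\in U$ with
$\|b'_j\|\le\kappa_j$ whose absolutely convex hull contains
$b_1,\dots,b_m$ and the unit ball of $U$.
\end{lemma}

\begin{proof}
Let $k=\dim U$; we may assume $k\ge1$. We construct linearly
independent $b'_1,\dots,b'_k$ by induction. Denote by $U_j$ the
span and by $C_j$ the absolutely convex hull of $b'_1,\dots,b'_j$,
with $U_0=C_0=\{0\}$. We require that $C_j$ contain $b_j$ and the
ball of $U_j$ of radius $\kappa_j/4$ centered at $0$.

Let $y$ be a point of $U_{j-1}$ nearest to $b_j$, and let
$\delta=\|b_j-y\|$. If $\delta\ge\kappa_j/2$, we let $b'_j=b_j$.
Otherwise we choose $b'_j$ so that
\[
\|b'_j\|=\dist(b'_j,U_{j-1})=\kappa_j,\qquad
b_j=y+\frac{\delta}{\kappa_j}\,b'_j.
\]
This is possible also for $\delta=0$, because $U_{j-1}\ne U$. In
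this second case $\|2y\|\le3\kappa_j=\kappa_{j-1}/4$, so $2y\in
C_{j-1}$ and $b_j\in C_j$.

In both cases $\dist(b'_j,U_{j-1})\ge\kappa_j/2$. Let $x=tb'_j+x'$
with $x'\in U_{j-1}$ and $\|x\|\le\kappa_j/4$. Then
$|t|\le\frac12$ and $\|2x'\|\le\frac32\kappa_j\le\kappa_{j-1}/4$.
Hence $x\in C_j$, which completes the induction.

For $j>k$ we let $b'_j=0$. Since $\kappa_k/4\ge1$ and
$\kappa_k/4\ge\kappa_j$ for $j>k$, the set $C_k$ contains the unit
ball and all of $b_1,\dots,b_m$.
\end{proof}

The next proof uses two standard devices: representing a Markov
chain by independent random maps of its state space, and sorting
the inputs of a finite automaton by the maps they induce on its
states.

\begin{proposition}\label{P:Matrix}
Let $\mathcal T$ be a $\tau$-forest, and let
$\{\varphi_Q\}_{Q\in\mathcal T}$ be $1$-Lipschitz functions on $M$
such that $\dim\lin\{\varphi_P|_Q:~P\ge Q\}\le m$ for every $Q$.
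Then the matrix $A(Q,e)=\nabla\varphi_Q(e)\one[e\in Q^2]$ on
$\mathcal T\times M^2$ satisfies
\[
\tn A\le c_m:=16m\cdot12^{m-1}(2m+1)^{2m+1}.
\]
\end{proposition}

\begin{proof}
Let $U_Q$ be the span of the restrictions to $Q^2$ of the
functions $\nabla\varphi_P$, $P\ge Q$, with the supremum norm.
Then $\dim U_Q\le m$, and for $R<Q$ restriction is a contraction
from $U_Q$ to $U_R$. Applying Lemma \ref{L:Cross} from the roots
downwards, we find $b_{Q,1},\dots,b_{Q,m}\in U_Q$ with
$\|b_{Q,j}\|\le\kappa_j$ whose absolutely convex hull contains the
unit ball of $U_Q$ and, if $Q$ is a child of $P$, all of the
$b_{P,j}|_{Q^2}$.

Let $J=\{-m,\dots,m\}$, $b_{Q,-j}=-b_{Q,j}$, and $b_{Q,0}=0$. If
$Q$ is a child of $P$, then each $b_{P,j}|_{Q^2}$, $j\in J$, is a
convex combination of $\{b_{Q,l}\}_{l\in J}$. So there is a random
map $\sigma_Q:J\to J$ such that
\[
\mathbb E\,b_{Q,\sigma_Q(j)}=b_{P,j}|_{Q^2}\qquad(j\in J).
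\]
We take these maps to be independent for different $Q$.

If some cube contains both points of $e$, let $Q(e)$ be the
smallest such cube. For $e\in Q^2$ let $Q=Q_0>Q_1>\dots>Q_k=Q(e)$
be the chain of all cubes between $Q$ and $Q(e)$, and let
$\sigma_{Q,e}=\sigma_{Q_k}\circ\dots\circ\sigma_{Q_1}$ (the
identity if $k=0$). By independence, $b_{Q,j}(e)=\mathbb
E\,b_{Q(e),\sigma_{Q,e}(j)}(e)$. For a map $\pi:J\to J$ consider
the random sets $E_Q^\pi=\{e\in Q^2:~\sigma_{Q,e}=\pi\}$. Then
\begin{equation}\label{E:Bj}
B_j(Q,e):=b_{Q,j}(e)\one[e\in Q^2]=\mathbb E\sum_{\pi:J\to
J}b_{Q(e),\pi(j)}(e)\,\one[e\in E_Q^\pi],
\end{equation}
where a product is $0$ whenever its indicator is $0$.

Fix $\pi$ and a realization of the random maps. We claim that the
family $\{E_Q^\pi\}_{Q\in\mathcal T}$ is laminar. Incomparable
cubes give disjoint sets. If $R<Q$, then there is a map $\zeta$
such that $\sigma_{Q,e}=\sigma_{R,e}\circ\zeta$ for all $e\in
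R^2$. So $\sigma_{Q,e}=\pi\circ\zeta$ for all $e\in E_R^\pi$.
Hence $E_R^\pi$ is contained in $E_Q^\pi$ if $\pi\circ\zeta=\pi$,
and is disjoint from it otherwise.

The coefficient $b_{Q(e),\pi(j)}(e)$ in \eqref{E:Bj} does not
depend on the row $Q$, and its absolute value is at most
$\kappa_1$. By Lemma \ref{L:Elem}{\bf (a)} and the triangle
inequality, $\tn{B_j}\le2\kappa_1(2m+1)^{2m+1}$. Finally,
$\nabla\varphi_Q|_{Q^2}$ lies in the unit ball of $U_Q$. Therefore
$A(Q,e)=\sum_{j=1}^mt_{Q,j}B_j(Q,e)$ with $|t_{Q,j}|\le1$, and
Lemma \ref{L:Elem}{\bf (c)} gives the stated bound.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:Threshold}]
Let $\tau$, $m$, and $\Lambda$ be given by Proposition
\ref{P:Rank}. Take the forests $\mathcal T_1,\dots,\mathcal T_K$
of Lemma \ref{L:Forests} for this $\tau$, and the functions
$\varphi_Q$ of Proposition \ref{P:Rank} for each forest. We claim
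that the functions $16\varphi_Q$, indexed by the disjoint union of
the forests, have the required properties.

If $x\ne y$ and $Q$ satisfies \eqref{E:Sep}, then
$\psi_Q(x)\ge\frac34r_Q$ and $\psi_Q(y)=0$. Hence
$\varphi_Q(x)-\varphi_Q(y)\ge r_Q/4\ge d(x,y)/16$.

Now fix one forest and write
\[
\nabla\varphi_Q(e)=\nabla\varphi_Q(e)\one[e\in
Q^2]+\nabla\varphi_Q(e)\one[e\notin Q^2]=A_1(Q,e)+A_2(Q,e).
\]
By Proposition \ref{P:Matrix}, $\tn{A_1}\le\Lambda c_m$. Let
$e=(x,y)$. If $A_2(Q,e)\ne0$, then one of the points $x,y$ lies in
$Q^\circ$ and the other lies outside $Q$. In that case $r_Q\le
d(x,y)/9$ and $|A_2(Q,e)|\le\frac54r_Q/d(x,y)$. Summing over the
cubes containing $x$ and over those containing $y$, we get
$\sum_Q|A_2(Q,e)|\le2\cdot\frac54\cdot\frac43\cdot\frac19<1$. So
$\tn{A_2}\le2$ by Lemma \ref{L:Elem}{\bf (b)}.

The matrix of the whole family is the sum of the matrices of the
$K$ forests, each completed by zero rows. Thus the theorem holds
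with $C(\lambda)=16K(\Lambda c_m+2)+1$.
\end{proof}

\section{Proofs of Theorems \ref{T:main} and \ref{T:Quot} and of the corollaries}\label{S:Emb}

We use the following result of Brunel and Sucheston
\cite{BS75,BS76}, in the form recorded in \cite[Section
2.1]{OR17}. It is stated there for nonreflexive $X$. The version
below follows because finite representability is transitive.

\begin{theorem}\label{T:BS}
For every nonsuperreflexive Banach space $X$ there is a Banach
space, finitely representable in $X$, with a basis $\{y_j\}$ such
that the norm of a finite sum $\sum_ja_jy_j$
\begin{itemize}

\item equals the norm of $\sum_ja_jy_{k_j}$ whenever
$k_1<k_2<\dots$;

\item does not increase if two consecutive coefficients
$a_k,a_{k+1}$ are replaced by $a_k+a_{k+1},0$.

\end{itemize}
\end{theorem}

Combining the two properties, we see that for every nondecreasing
map $\nu:\{1,\dots,l\}\to\mathbb N$
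\begin{equation}\label{E:Merge}
\Big\|\sum_{j=1}^la_jy_{\nu(j)}\Big\|\le\Big\|\sum_{j=1}^la_jy_j\Big\|.
\end{equation}

\begin{lemma}\label{L:Factor}
Let $X$ be nonsuperreflexive, and let $A$ be a matrix on $I\times
E$ with $\tn A<1$. Then there are $x_e\in X$ and $x_i^*\in X^*$
such that $\|x_e\|\le1$, $\|x_i^*\|\le8$, and $x_i^*(x_e)=A(i,e)$
for all $i\in I$, $e\in E$.
\end{lemma}

\begin{proof}
A threshold matrix multiplied by a number from $[-1,1]$ is a
threshold matrix. So in a representation of $A$ with
$\sum_k|\beta_k|<1$ we may assume that the $\beta_k$ are positive
and rational. Repeating terms and adding zero terms, we get
\[
A=\frac1n\sum_{k=1}^nA_k,\qquad A_k(i,e)=c_k(e)\one[t_k(e)\le
s_k(i)],\quad|c_k|\le1.
\]
We may also assume that $1\le t_k(e)<T$ and $0\le s_k(i)<T$ for
some integer $T$.

We first work in the space of Theorem \ref{T:BS}. Let
$\delta_k=y_{2k-1}-y_{2k}$ and $\mu=\|\sum_{k=1}^n\delta_k\|>0$.
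The norm of $\sum_ka_k\delta_k$ does not change when the indices
are shifted, and does not increase when terms are deleted. It
follows that
\begin{equation}\label{E:Sub}
\frac{\mu}{2n}\Big|\sum_{k=1}^na_k\Big|\le\Big\|\sum_{k=1}^na_k\delta_k\Big\|\le2\mu\max_k|a_k|.
\end{equation}
For the right inequality, treat the positive and negative
coefficients separately and use convexity. For the left one, add
the shifts of $\sum_{k=1}^na_k\delta_k$ by $0,1,\dots,2n-1$ and
delete all terms except those with indices $n+1,\dots,2n$. Each
remaining term has the coefficient $\sum_ka_k$.

By \eqref{E:Sub} and the Hahn-Banach theorem there is a functional
$y^*$ with $\|y^*\|\le4$ and $y^*(\delta_k)=2\mu/n$ for $k\le n$.
Let
\[
x_e=\frac1{2\mu}\sum_{k=1}^nc_k(e)\left(y_{(k-1)T+t_k(e)}-y_{kT}\right).
\]
By the first property in Theorem \ref{T:BS} and \eqref{E:Sub},
$\|x_e\|\le1$. For $i\in I$ define a linear operator $S_i$ on
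$\lin\{y_1,\dots,y_{nT}\}$ by
\[
S_iy_{(k-1)T+t}=\begin{cases}y_{2k-1}&\hbox{ if }1\le t\le s_k(i),\\
y_{2k}&\hbox{ if }s_k(i)<t\le T.\end{cases}
\]
By \eqref{E:Merge}, $\|S_i\|\le1$. Also
$S_ix_e=\frac1{2\mu}\sum_kA_k(i,e)\delta_k$. So $x_i^*=y^*\circ
S_i$ has norm at most $4$ and satisfies $x_i^*(x_e)=A(i,e)$.

It remains to map $\lin\{y_1,\dots,y_{nT}\}$ into $X$ by an
isomorphism of norm $1$ whose inverse has norm at most $2$, and to
extend the resulting functionals to $X$.
\end{proof}

\begin{proposition}\label{P:Finite}
Let $X$ be nonsuperreflexive and let $M$ be a finite
$\lambda$-doubling metric space. Then there are finite-dimensional
subspaces $N\subset G\subset X$ such that $M$ embeds into $G/N$
with distortion at most $8C(\lambda)$.
\end{proposition}

\begin{proof}
Let $\{\varphi_i\}$ be given by Theorem \ref{T:Threshold}. By
Lemma \ref{L:Factor} there are $x_e\in X$, $e\in M^2$, and
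$x_i^*\in X^*$ with $\|x_e\|\le1$, $\|x_i^*\|\le8C(\lambda)$, and
$x_i^*(x_e)=\nabla\varphi_i(e)$. Let $G=\lin\{x_e\}$ and
$N=G\cap\bigcap_i\ker x_i^*$. Fix $o\in M$ and define $\Phi:M\to
G/N$ by
\[
\Phi(u)=d(u,o)\,x_{(u,o)}+N.
\]
For $u,v\in M$ the functional $x_i^*$ takes the same value
$\varphi_i(u)-\varphi_i(v)$ at the vectors
$d(u,o)x_{(u,o)}-d(v,o)x_{(v,o)}$ and $d(u,v)x_{(u,v)}$. Hence
\[
\Phi(u)-\Phi(v)=d(u,v)\,x_{(u,v)}+N,
\]
and $\|\Phi(u)-\Phi(v)\|\le d(u,v)$. Since the $x_i^*$ vanish on
$N$, we also have
\[
8C(\lambda)\|\Phi(u)-\Phi(v)\|\ge\max_i|\varphi_i(u)-\varphi_i(v)|\ge
d(u,v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Quot}]
{\bf (a)} Let $\{(M_n,\lambda_n)\}_{n=1}^\infty$ list all pairs in
which $M_n$ is a finite $\lambda_n$-doubling space with rational
distances. We use Mazur's construction to choose closed subspaces
$X=X_1\supset X_2\supset\dots$ of finite codimension, and
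finite-dimensional subspaces $N_n\subset G_n\subset X_n$. The
space $X_n$ is nonsuperreflexive, so Proposition \ref{P:Finite}
gives $N_n$ and $G_n$ such that $M_n$ embeds into $G_n/N_n$ with
distortion at most $8C(\lambda_n)$. We then choose $X_{n+1}$ so
that $\|g\|\le2\|g+x\|$ for all $g\in G_1+\dots+G_n$ and $x\in
X_{n+1}$.

For every finite sum $\sum_kg_k$ with $g_k\in G_k$ we get
$\|g_n\|\le4\|\sum_kg_k\|$. Let $N$ be the closed linear span of
all $N_n$, and let $Y=X/N$. For $g\in G_n$ we have
\[
\dist(g,N)\le\dist(g,N_n)\le4\dist(g,N).
\]
So $M_n$ embeds into $Y$ with distortion at most $32C(\lambda_n)$.

If $(M,d)$ is any finite $\lambda$-doubling space and
$\varepsilon>0$ is rational and small, then
$d'=\varepsilon\lceil d/\varepsilon\rceil$ is a rational metric
with $d\le d'\le2d$, and $(M,d')$ is $\lambda^2$-doubling. This
proves {\bf (a)} with $D(\lambda)=64C(\lambda^2)$.
\medskip

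{\bf (b)} Subsets of a $\lambda$-doubling space are
$\lambda^2$-doubling. So {\bf (b)} follows from {\bf (a)} and the
theorem of Ostrovskii \cite{Ost12}: if the finite subsets of a
locally finite metric space embed into a Banach space with
uniformly bounded distortions, then the whole metric space admits
a bilipschitz embedding into that Banach space.
\medskip

{\bf (c)} A $\lambda$-doubling space $M$ has a dense sequence
$\{u_k\}$. By {\bf (a)} there are $1$-Lipschitz maps
$\Phi_n:\{u_1,\dots,u_n\}\to Y$ with $\Phi_n(u_1)=0$ and with
$D(\lambda^2)$-Lipschitz inverses. Put $\Phi_n(u)=0$ for all other
$u\in M$. The map $u_k\mapsto(\Phi_n(u_k))_{n}\in Y^{\mathcal U}$
has distortion at most $D(\lambda^2)$ and extends to $M$ by
continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We write $s'$ for the exponent conjugate to $s$ and use three
known facts.
\begin{itemize}

\item For every $q>2$ there is a nonreflexive Banach space $Z_q$
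of type $2$ and cotype $q$ (Pisier and Xu \cite{PX87}; see also
\cite[Chapter 12]{Pis16}).

\item The dual of a space of type $s>1$ has cotype $s'$
\cite{MP76}.

\item A space of type greater than $1$ is $K$-convex \cite{Pis82},
and the dual of a $K$-convex space of cotype $q$ has type $q'$
\cite{MP76}.

\end{itemize}

Let $X=Z_q$ if $q>2$, and let $X=(Z_{p'})^*$ if $q=2$ (so that
$p<2$). In both cases $X$ is nonreflexive and has type $p$ and
cotype $q$. Let $Y$ be the quotient of $X$ given by Theorem
\ref{T:Quot}. Type passes to quotients, so $Y$ has type $p$. The
space $Y^*$ is a subspace of $X^*$ and thus has type $q'$. Hence
$Y\subset Y^{**}$ has cotype $q$. Type and cotype pass to
ultrapowers, so $Y^{\mathcal U}$ is the required space.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Heis}]
The discrete Heisenberg group is locally finite and doubling, so
the ``only if'' part follows from Theorem \ref{T:Quot}{\bf (b)}.
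For the ``if'' part, recall that quotients of superreflexive
spaces are superreflexive, and that the group admits no
bilipschitz embedding into a superreflexive space \cite{ANT13}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Cotype}]
The space given by Theorem \ref{T:main} for $(p,q)=(\frac32,2)$ is
$K$-convex \cite{Pis82} and has cotype $2$. Mendel and Naor
\cite[Theorem 4.1]{MN08} proved that every $K$-convex space of
cotype $2$ satisfies the inequality of Corollary \ref{C:Cotype},
with $C$ and $\Gamma$ depending only on the space. The inequality
passes to $M$, with $\Gamma$ multiplied by the distortion of the
embedding.
\end{proof}

\end{document}
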